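# Tight bounds on the number of simple drawings and of pseudo-segment intersection graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph with $n$ vertices and $m$ edges has at most $2^{O((mn)^{2/3})}$ simple drawings up to weak isomorphism, and that this is best possible at every density. Consequently, there are $2^{\Theta(n^{4/3})}$ intersection graphs of $n$ pseudo-segments, and $K_n$ has $2^{\Theta(n^2)}$ simple drawings up to weak isomorphism. This determines the order of the exponent in two enumeration problems of Pach and Tóth.

## 1. Introduction

A drawing of a graph in the plane is *simple* if any two edges have at most one common point, which is a common endpoint or a proper crossing. Two drawings of a labelled graph $G$ are *weakly isomorphic* if the same pairs of edges cross. Let $T_w(G)$ be the number of weak isomorphism classes of simple drawings of $G$.

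A family of *pseudo-segments* is a simple drawing of a matching. Thus any two of the curves are disjoint or cross once, and tangencies are excluded. Let $\mathrm{PS}(n)$ be the number of labelled intersection graphs of $n$ pseudo-segments.

### Previous results

- **Pseudo-segments.** Pach and Tóth [PT] proved $\mathrm{PS}(n)\le 2^{o(n^2)}$, and Kynčl [Ky] improved this to $2^{O(n^{3/2}\log n)}$. Fox, Pach and Suk [FPS] proved $\mathrm{PS}(n)\ge 2^{\Omega(n^{4/3})}$. For the special case of $x$-monotone curves they obtained the upper bound $2^{O(n^{4/3}\log^2 n)}$.
- **Complete graphs.** Pach and Tóth, and also Kynčl, proved $2^{\Omega(n^2)}\le T_w(K_n)\le 2^{O(n^2\log n)}$; see [PT, Ky]. Kynčl [Ky] improved the upper bound to $2^{n^2\alpha(n)^{O(1)}}$, where $\alpha$ is the inverse Ackermann function.
- **General graphs.** For $G$ with $n$ vertices, $m$ edges and no isolated vertices, Kynčl [Ky] proved $T_w(G)\le 2^{O(m\sqrt n\log n)}$ when $m<n^{3/2}$, and $T_w(G)\le 2^{O(n^2\log(m/n))}$ for denser graphs.

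### New results

**Theorem 1.** *Every graph $G$ with $n$ vertices and $m$ edges satisfies*
$$T_w(G)\le 2^{O((mn)^{2/3})}.$$
*Conversely, if $n$ is large and $n/2\le m\le n^2$, then some graph $G$ with at most $n$ vertices and at most $m$ edges has $T_w(G)\ge 2^{\Omega((mn)^{2/3})}$.*

Together with the lower bounds quoted above, this gives the following.

**Corollary 2.** $\mathrm{PS}(n)=2^{\Theta(n^{4/3})}$ *and* $T_w(K_n)=2^{\Theta(n^2)}$.

### Method

We start from an idea of Alon, Moran and Yehudayoff [AMY]. They order the rows of a matrix of small VC dimension so that its columns have few sign changes, following Welzl [We], and count such matrices by recording only the changes. Locating a change costs a logarithmic number of bits.

We use such an order to record only the *rounded sizes* of the rows' restrictions to a smaller ground set. In our setting, these rounded sizes define a new order with few sign changes on the smaller set. The step can therefore be iterated with no logarithmic loss (Section 2). This iteration was suggested by the fractional cascading of Chan and Zheng [CZ]. Sections 3 and 4 reduce drawings to these matrices by planar separators. For related uses of separators on arbitrary curves, see [SZ].

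We count by sending messages to a decoder. A list of $k$ integers whose absolute values sum to at most $V$ can be sent with $O(k+V)$ bits. It can also be sent with $O(k\log(2+V/k))$ bits, since there are at most $2^k\binom{V+k}{k}$ such lists. All implied constants are absolute.

## 2. Monotone sequences of sets

Let $P$ be a linearly ordered set of $n\ge1$ points. Write $A<B$ if every element of $A$ is smaller than every element of $B$. A sequence $S_1,\dots,S_m\subseteq P$ is *monotone* if
$$S_i\setminus S_j<S_j\setminus S_i\qquad\text{for all } i<j.$$
Equivalently, its incidence matrix has no submatrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Monotonicity is therefore preserved by taking subsequences, by restricting to a subset of $P$, and by transposing the matrix.

A *sweep* starts from the given order of $P$ and repeatedly swaps two adjacent elements, swapping each pair at most once. A swap of positions $h,h+1$ has *height* $h$. It *creates* one new initial segment, of size $h$. A sweep has at most $n+1+\binom n2\le 2n^2$ different initial segments.

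**Lemma 3.** *A sequence is monotone if and only if its terms are initial segments of one sweep at nondecreasing times.*

*Proof.* Suppose the terms are such initial segments. Let $i<j$, $q\in S_i\setminus S_j$ and $p\in S_j\setminus S_i$. Then $q$ first precedes $p$ and later follows it, so $q<p$.

Conversely, given a monotone sequence, move $S_1,S_2,\dots$ to the front in turn. At stage $i$, repeatedly swap some $q\notin S_i$ with an immediately following $p\in S_i$. If $p<q$, then $q$ overtook $p$ at a stage $h<i$. This gives $q\in S_h\setminus S_i$ and $p\in S_i\setminus S_h$, contradicting monotonicity. So every swap creates an inversion, and no pair is swapped twice. ∎

The next lemma gives an explicit order with few sign changes.

**Lemma 4.** *Let $S_1,\dots,S_m$ be monotone, let $Q\subseteq P$, and let $\sigma,\sigma'$ be positive integers with $\sigma'\ge\sigma/4$. Given all the numbers $\lfloor |S_i|/\sigma\rfloor$, all the numbers $\lfloor |S_i\cap Q|/\sigma'\rfloor$ can be sent with $O(m+n^2/\sigma^2)$ bits.*

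*Proof.* Group the terms by the value of $\lfloor |S_i|/\sigma\rfloor$. Let $S_i^-$ be the previous term in the group of $S_i$, or $\emptyset$ if there is none. We claim that
$$\sum_i|S_i\triangle S_i^-|\le 2\sigma m+2n^2/\sigma. \tag{1}$$

The first term of group $0$ contributes less than $\sigma$. There are at most $n/\sigma$ other groups, and their first terms contribute at most $n^2/\sigma$ in total.

Take a sweep from Lemma 3, and consider consecutive terms $S_h,S_i$ of group $a$. Let $B_a$ be the block of positions $a\sigma+1,\dots,(a+1)\sigma$. At most $2\sigma$ points lie in $B_a$ at the time of $S_h$ or at the time of $S_i$. Every other point of $S_h\triangle S_i$ traverses $B_a$ between these times, so it makes at least $\sigma$ moves into positions of $B_a$. No move is counted for two pairs of consecutive terms, and there are fewer than $n^2$ moves. This proves (1).

The decoder knows the groups. Send the differences
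$$\lfloor |S_i\cap Q|/\sigma'\rfloor-\lfloor |S_i^-\cap Q|/\sigma'\rfloor .$$
Each has absolute value at most $1+|S_i\triangle S_i^-|/\sigma'$, so (1) gives the bound. ∎

**Lemma 5.** *Given the sizes of its terms, a monotone sequence of length $m$ can be sent with $m+O(n^2)$ bits.*

*Proof.* Distinct sets $S,S'$ of equal size are incomparable, so monotonicity forbids the subsequence $S,S',S$. Use one bit per term to say whether it equals the previous term of the same size. It remains to send at most $2n^2$ distinct sets. Let $f(n)$ be the worst-case cost of this, so $f(1)=0$.

For $n\ge2$, split $P$ into two halves. Lemma 4 with $\sigma=\sigma'=1$ sends the sizes of the restrictions to each half. Then recurse in each half. This gives
$$f(n)\le O(n^2)+f(\lfloor n/2\rfloor)+f(\lceil n/2\rceil),$$
so $f(n)=O(n^2)$. ∎

A set $S$ *splits* $Q$ if $\emptyset\ne S\cap Q\ne Q$. The following lemma is a combinatorial version of hierarchical cuttings [Ch], built from levels in the spirit of [Ma].

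**Lemma 6.** *Let $S_1,\dots,S_m$ be monotone and let $2^J\le m$. There are successively finer partitions $\mathcal P_0=\{P\},\mathcal P_1,\dots,\mathcal P_J$ of $P$ such that:*

- *each part has at most 18 children, and $|\mathcal P_j|\le 6\cdot4^j$;*
- *each part of $\mathcal P_j$ has at most $\lceil n/4^j\rceil$ points and is split by at most $10m/2^j$ terms.*

*Proof.* The sets $R_p=\{i:p\in S_i\}$ form a monotone sequence on $[m]$. Take a sweep of $[m]$ for this sequence. Make one chronological list of *events*, consisting of all swaps and all points $p$. Place $p$ at a time when $R_p$ is an initial segment, and give it height $|R_p|$.

Let $W$ be the power of two with $m<W\le2m$. Put $s_j=W/2^j$ and $n_j=\lceil n/4^j\rceil$. A *band* of level $j$ is an interval of heights $[as_j,(a+1)s_j)$, and its *enlargement* is $[(a-1)s_j,(a+2)s_j)$. A *cell* of level $j$ is a band together with an interval of events that contains

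- at most $s_j^2$ swaps with height in the enlargement, and
- at most $n_j$ points with height in the band.

These points form the part associated with the cell. Empty parts are ignored.

Level 0 has one cell, with band $[0,W)$ and all events. To refine a cell, halve its band. For each half, scan the interval, and cut it as soon as one of the two counts since the last cut reaches its limit for level $j+1$. The enlargement of a half lies in that of the whole band, and each limit drops by a factor of at most 4. So each half receives at most 8 cuts, and the cell has at most 18 children.

A height lies in at most three enlargements of a given level. Hence the total number of cuts made at this step is at most
$$3\binom m2\Big/s_{j+1}^2+n/n_{j+1}\le 3\cdot4^{j+1}.$$
The numbers of cells thus satisfy $N_{j+1}\le2N_j+3\cdot4^{j+1}$, and $N_j\le6\cdot4^j$ by induction.

Suppose $S_i$ splits the part of a cell with band $[as,(a+1)s)$, where $s=s_j$. During the cell's interval, the position of $i$ is less than $(a+1)s$ at some time and greater than $as$ at some time. At most $3s$ indices start the interval in a position belonging to the enlargement. Any other such index takes part in at least $s$ swaps with height in the enlargement, so there are at most $2s$ of those. Thus at most $5s\le10m/2^j$ terms split the part. ∎

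**Proposition 7.** *For $m\ge n$, the number of families of at most $m$ subsets of $P$ that can be listed as a monotone sequence is $2^{O((mn)^{2/3})}$.*

*Proof.* Such a family has at most $2n^2$ members, so assume $m\le2n^2$.

*Sending the sizes.* Take a sweep whose initial segments include the family. We put it into the usual normal form for sorting networks (cf. [Kn]). Whenever a swap of height $h$ is immediately followed by one of height at most $h-2$, perform them in the opposite order. This preserves the collection of initial segments and decreases the height sequence lexicographically. Eventually the height drops by at most 1 at each step, so its total variation is $O(n^2)$.

List the initial segments of the starting order by size, followed by the created sets in time order. Keep only the members of our family, and append empty sets to reach length $m$. One extra bit records whether $\emptyset$ belongs to the family. We obtain a monotone sequence $S_1,\dots,S_m$ whose sizes have total variation $O(n^2)$. Sending the sizes costs
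$$O(m\log(2+n^2/m))=O((mn)^{2/3})$$
bits.

*Descending the hierarchy.* Let $J\ge0$ be largest with $8^J\le2n^2/m$. Then $2^J\le m$ and $4^J\le2n$. Send the partitions of Lemma 6 with $O(nJ)=O(m2^J)$ bits. Put $\sigma_j=4^{J-j}$ and $k=n/4^J$. Every $Q\in\mathcal P_j$ satisfies $|Q|/\sigma_j\le3k$.

For each $Q\in\mathcal P_j$, the decoder will learn which terms $S_i$ split $Q$, and the number $\lfloor|S_i\cap Q|/\sigma_j\rfloor$ for each of them. This is already known for $j=0$.

Let $Q'$ be a child of $Q$. For each term that splits $Q$, say whether it contains, misses or splits $Q'$. Then apply Lemma 4 to the restrictions of these terms to $Q$. This costs $O(m/2^j+k^2)$ bits per child.

At level $J$ the sizes are exact, and Lemma 5 sends the restrictions themselves with $O(m/2^J+k^2)$ bits per part. Every $S_i$ is now determined. The total cost is
$$\sum_{j=0}^J O\big(4^j(m/2^j+k^2)\big)=O(m2^J+n^2/4^J)=O((mn)^{2/3}).\qquad∎$$

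## 3. Arcs in a disc

### 3.1 Definitions and standard facts

A *marked disc* is an oriented closed disc $\Delta$ with a set $P$ of $n\ge1$ labelled interior points. Two corner points divide its boundary into two open intervals, the *floor* and the *roof*. The orientation orders the floor from left to right.

An *arc* is a simple curve whose two ends lie in $P$ or on the floor, and which otherwise avoids $P\cup\partial\Delta$. There are three kinds:

- an *edge* has both ends in $P$;
- a *ray* has one end in $P$, called its *source*, and one on the floor;
- a *chord* has both ends on the floor.

The *inside* of a chord $c$ is the side away from the roof. We write $S(c)$ for the set of points of $P$ inside $c$, and require $S(c)\ne\emptyset$.

A *system* is a finite set of arcs with distinct floor ends, in which any two arcs have at most one common point. That point must be a common end in $P$ or a proper crossing. Isotopies move arcs through arcs, so floor ends may slide.

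We use the standard theory of geodesic representatives (see [FM, §1.2]). Remove $P$ and the corners, and choose a hyperbolic metric with cusps at $P$, geodesic floor and roof, and ideal corners. The following facts hold.

- Each isotopy class of arcs contains a unique geodesic that is perpendicular to the boundary at its boundary ends.
- Two distinct such geodesics cross no more often than any other representatives of their classes.
- Both statements also apply to simple curves from the floor to the roof that have points of $P$ on both sides.

Replacing the arcs of a system by their geodesics, one for each class, therefore gives a system. We call such a system *taut*.

A *letter* is an isotopy class of rays or chords, directed so as to start on the floor. A ray gives one letter and a chord gives two. The starting points of the geodesics define the *canonical order* of letters. It has the following property.

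> **(O)** Fix a lift $\tilde L$ of the floor to the universal cover. If arcs representing two different letters have disjoint lifts starting on $\tilde L$, then their starting points are in canonical order.

Indeed, the two lifts have different destinations, each a lifted cusp or another lift of the floor. Disjoint lifts start in the order determined by their destinations along the circle at infinity. This applies also to the geodesic lifts, which are disjoint because both are perpendicular to $\tilde L$.

In particular, neither the canonical order nor the crossing relation of a taut system depends on the metric.

### 3.2 Chords

Two sets $S,S'$ *overlap* if $S\cap S'$, $S\setminus S'$ and $S'\setminus S$ are all nonempty. The next proof uses the ABA-free property of pseudo-halfplanes (cf. [KP]).

**Lemma 8.** *In a taut system of chords, the sets $S(c)$ are distinct, and two chords cross if and only if their sets overlap. There is a linear order of $P$ for which these sets, listed by left ends, form a monotone sequence. This order and the family of sets determine the order of the left ends and the order of the right ends.*

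*Proof.* Two chords have disjoint insides, are nested, or cross. Nested chords have strictly nested sets, since they are not isotopic. Crossing chords form three triangles with the floor. Each triangle has two right angles, so it must contain a point of $P$. Hence the three cases correspond exactly to disjoint, strictly nested and overlapping sets.

Let chords $a,b,c$ have left ends $l_a<l_b<l_c$ and right ends $r_a,r_b,r_c$. We claim that there are no points
$$x\in (S(a)\cap S(c))\setminus S(b),\qquad y\in S(b)\setminus(S(a)\cup S(c)). \tag{2}$$
If there were, we would get in turn $l_c<r_a$, $r_a<r_b$ and $r_b<r_c$. So the three chords would cross pairwise and divide the disc into at most seven regions. Six of these touch the boundary, and they are inside exactly the following sets of chords: $\emptyset,a,ab,abc,bc,c$. The points $x,y$ would need two further regions, a contradiction.

Order $P$ lexicographically: put $p<q$ if the first chord separating them has $p$ inside, and break ties by a fixed order. Let $b$ precede $c$, and let $p\in S(b)\setminus S(c)$ and $q\in S(c)\setminus S(b)$. If $q<p$, some chord $a$ before $b$ has $q$ inside and $p$ outside, which gives (2). So the sequence is monotone.

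For nested sets, containment determines both orders of ends. For two incomparable sets, the left ends and the right ends come in the same order, and monotonicity determines it. ∎

A taut system therefore has at most $2n^2$ chords. It also has at most $n$ rays with a given source, since the wedge between two consecutive ones contains another point of $P$.

### 3.3 Crossing-free subsystems

We use two crossing lemmas. Both concern drawings with $v$ vertices and $e>4v$ edges.

**(C1)** [KPTU, Theorem 1(ii)]. Suppose a loopless multigraph is drawn so that any two parallel edges form a simple closed curve with a vertex on each side. Then there are $\Omega(e^{5/2}/v^{3/2})$ crossings.

**(C2)** (cf. [PT2]). In any drawing of a simple graph, at least $e^3/(64v^2)$ pairs of edges with four distinct endpoints cross an odd number of times.

For (C2), the Hanani–Tutte theorem gives at least $e-3v$ such pairs. Apply this to a random induced subgraph that keeps each vertex with probability $4v/e$.

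**Lemma 9.** *A taut system of $N\ge13n$ arcs, all rays or all chords, has $\Omega(N^{5/2}/n^{3/2})$ crossing pairs.*

*Proof.* For rays, extend them below the floor to one new vertex without adding crossings. Add an isolated vertex beyond the roof, and perturb any multiple crossing points. Then (C1) applies with $v=n+2$.

For chords, we use a duality between graphs and pseudoline arrangements in the spirit of [TT]. By Lemmas 8 and 3, their sets are initial segments of a sweep, and at least $N-n$ of them are created by swaps. Place $P$ in order on a horizontal line. Suppose a set $S$ is created by swapping $q<p$, so $p\in S$ and $q\notin S$. Draw an $x$-monotone edge from $q$ to $p$ that passes above the intermediate points in $S$ and below the other intermediate points. The resulting graph is simple.

By (C2) and Lemma 8, it suffices to prove the following: if edges $qp$ and $q'p'$ have four distinct endpoints and cross an odd number of times, then their sets $S,S'$ overlap.

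Put $a=\max(q,q')$ and $b=\min(p,p')$, so $a<b$. Name the edges so that $qp$ is the upper one at $a$ and the lower one at $b$. Then
$$(a=q'\in S\ \text{ or }\ a=q\notin S')\qquad\text{and}\qquad(b=p\in S'\ \text{ or }\ b=p'\notin S).$$
In every case, $a$ precedes $b$ just before $S$ is created, and $b$ precedes $a$ just after $S'$ is created. Inversions are never undone, so $S$ is created first. The same principle gives three further facts.

- If $a=q$, then $q'<q$ is not inverted when $S'$ is created. It was not inverted earlier, so $q'\in S$.
- If $b=p$, then $p<p'$ is not inverted when $S'$ is created, so $p'\notin S$.
- If $b=p'$, then $p'<p$ is already inverted when $S$ is created, so $p\in S'$.

Thus in all cases $q'\in S\setminus S'$, $p\in S\cap S'$ and $p'\in S'\setminus S$. ∎

Counting crossing-free subsets by a crossing lemma goes back to [ACNS]. We use the Kleitman–Winston procedure [KW].

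**Lemma 10.** *Let $s\ge1$. A taut system of only rays, or of only chords, has $2^{O(s\log(2+n/s))}$ crossing-free subsets of size at most $s$.*

*Proof.* Put $\lambda=2+n/s$, and let $j_0$ be least with $2^{j_0}\ge13\lambda^2$. Let $I$ be such a subset, and start with $A$ equal to the whole system.

While $|A|>2^{j_0}n$, take an arc of $A$ that crosses the most arcs of $A$, breaking ties by a fixed rule. Record whether it belongs to $I$, and delete it from $A$. If it belongs to $I$, also delete all arcs that cross it.

Phase $j$ consists of the steps with $2^jn<|A|\le2^{j+1}n$. It has at most $2^jn$ steps. By Lemma 9, each positive answer deletes $\Omega(2^{3j/2})$ arcs, so the phase has $O(n2^{-j/2})$ positive answers. Their positions cost $O(jn2^{-j/2})$ bits. The sum over $j\ge j_0$ is
$$O((n/\lambda)\log\lambda)=O(s\log\lambda).$$

The answers determine the final set $A$ and the set $I\setminus A$. Since $|A|\le26\lambda^2n$, there are $2^{O(s\log\lambda)}$ choices for $I\cap A$. ∎

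### 3.4 A balanced cut

Call a taut system *admissible* if it has no chords and every point of $P$ is an end of some arc. Its *weight* $M$ is the number of rays plus twice the number of edges. Each point is an end of at most $n$ rays and $n-1$ edges, so
$$n\le M\le2n^2. \tag{3}$$

**Lemma 11.** *For an admissible system of weight $M$ with $n\ge2$, there is a simple curve $\gamma$ from the floor to the roof that avoids $P$, has at most $2n/3$ points on each side, and crosses the arcs $O(M)$ times in total.*

*Proof.* Perturb any multiple crossing points. Contract $\partial\Delta$ to a vertex $z$, make each crossing a vertex, and subdivide every resulting edge once. This gives a simple graph $H$ embedded in the sphere. The degrees of the vertices in $P\cup\{z\}$ sum to at most $2M$, and all other degrees are at most 4.

A component of $H$ formed by $k$ arcs has diameter $O(k)$. To see this, join two of its vertices by a shortest sequence of successively intersecting arcs. By minimality, any arc meets at most three members of the sequence. Two different arcs share at most two points, counting $z$. So the union of the sequence has $O(k)$ vertices.

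Extend $H$ to a triangulation $H'$ by adding edges. Any two vertices are joined by a path that visits each component of $H$ at most once, so $H'$ has diameter $O(M)$.

By the fundamental-cycle lemma of Lipton and Tarjan [LT, Lemma 2 and its proof], a vertex-weighted triangulation of radius $r$ has a cycle with at most $2r+1$ vertices and at most two thirds of the weight strictly on either side. Apply this to $H'$ with unit weights on $P$.

A path or cycle of length $O(M)$ in $H'$ can be perturbed to pass each of its vertices on a prescribed side. By the degree bounds, the perturbed curve crosses the arcs $O(M)$ times. Assign the points of $P$ on our cycle one at a time to the currently smaller side. Since $\lceil n/2\rceil\le2n/3$, we obtain a simple closed curve $C$ in the interior of $\Delta$ with $O(M)$ crossings and at most $2n/3$ points on each side.

Similarly perturb a shortest path from $z$ to a point of $P$ enclosed by $C$. Start it at a corner of $\Delta$, at a cost of at most $M$ more crossings, and stop it when it first meets $C$. Let $\gamma$ run from the floor along one side of this path, around $C$, and back along the other side to the roof. ∎

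## 4. The upper bound

The *type* of an admissible system consists of:

- its edges, as pairs of points of $P$;
- the list of the sources of its rays, in floor order;
- the set of crossing pairs of arcs.

**Proposition 12.** *For some constant $C$, there are at most $2^{C(Mn)^{2/3}}$ types of admissible systems of weight $M$ on $n$ labelled points.*

*Proof.* We use induction on $n$. For $n=1$ there is one type. Let $n\ge2$, and let $\mathcal A$ be an admissible system of weight $M$.

**Cutting.** Replace the curve $\gamma$ of Lemma 11 by its geodesic, and perturb it slightly to avoid the crossings of $\mathcal A$. It divides the floor into intervals $I_1<I_2$, and divides $\Delta$ into marked discs $\Delta_1,\Delta_2$. Their point sets $P_i$ have sizes $n_i\le2n/3$. The floor of $\Delta_1$ is $I_1$ followed by $\gamma$. The floor of $\Delta_2$ is $\gamma$, in the opposite direction, followed by $I_2$.

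The arcs are cut into $O(M)$ *pieces*. An arc that avoids $\gamma$ counts as one piece. A piece with both ends on the floor of $\Delta_i$ has a point inside. Otherwise, before the perturbation, it would bound a geodesic bigon or a geodesic triangle with two right angles.

Hence the pieces in $\Delta_i$ form a system. Make it taut in $\Delta_i$. Let $\mathcal C_i$ be its set of chords, and let $\mathcal A_i$ be its set of edges and rays. Each $\mathcal A_i$ is admissible, and their weights satisfy $M_1+M_2\le M$.

**The message.** It has three parts.

1. Send $P_1,P_2,M_1,M_2$ with $O(M)$ bits. Send the types of $\mathcal A_1$ and $\mathcal A_2$ by induction.

2. For each $i$, send the order of $P_i$ from Lemma 8 and the family $\{S(c):c\in\mathcal C_i\}$. By Proposition 7, this costs $O(n\log n+(Mn)^{2/3})$ bits. The decoder now knows three sorted lists: left chord ends, right chord ends and ray ends. Send their interleaving with $O(M)$ bits. This gives the canonical order of all letters of $\mathcal A_i\cup\mathcal C_i$.

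3. For each $p\in P$, consider its *star*, the set of arcs of $\mathcal A$ ending at $p$. Let $s_p$ be its number of pieces, so $\sum_p s_p=O(M)$. Send $s_p$ and the number $g_p$ of crossings of the star with $\gamma$ in unary. For each $i$, send the set of ray classes and the set of chord classes that occur among the star's pieces in $\Delta_i$, with their multiplicities in unary.

The pieces of a star do not cross each other, so neither do their geodesics. The decoder knows which rays cross from part 1, and which chords cross from part 2. So Lemma 10 applies to the sets in part 3. By Hölder's inequality, that part costs
$$O\Big(\sum_p s_p\log(2+n/s_p)\Big)=O\Big(M+n^{1/3}\sum_p s_p^{2/3}\Big)=O\big(M+(Mn)^{2/3}\big).$$

By (3), the whole message apart from the two recursive types has at most $K(Mn)^{2/3}$ bits, where $K$ is an absolute constant. We show in three steps that the message determines the type of $\mathcal A$.

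**(a) Recovering the arcs.** Fix $p\in P$. The pieces of its star are disjoint outside $P$. By (O), their ends appear along the floor of $\Delta_i$ in canonical order, with copies of the same letter consecutive. Disjoint copies of a chord class are nested. So the decoder knows the list of ends along each floor, the letter at each end, and which ends are joined by chords.

The last $g_p$ ends in $\Delta_1$ are glued, in reverse order, to the first $g_p$ ends in $\Delta_2$. Following these gluings recovers every ray of the star and every edge of the star that meets $\gamma$. The edges that avoid $\gamma$ are exactly the edges of $\mathcal A_1$ and $\mathcal A_2$.

Thus, for every arc of $\mathcal A$, the decoder knows its ends in $P$ and the sequence of the directed classes of its pieces.

**(b) Recovering the order of the rays.** Read each ray from the floor to its source as a word of letters. A ray starting in $\Delta_1$ precedes one starting in $\Delta_2$. We claim that rays starting in the same $\Delta_i$ are ordered lexicographically, using the canonical orders.

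Lift two such rays to the universal cover so that they start on the same lift of the floor. The lifts are disjoint, because $\mathcal A$ is taut. The lifts of $\gamma$ divide the cover into copies of the universal covers of the punctured discs $\Delta_1$ and $\Delta_2$.

As long as the two words agree on a chord letter, the lifted pieces run side by side to the same lift of $\gamma$. They enter the next copy in the same left-to-right order. If the words also agreed on a ray letter, the two lifts would have the same destination, and the rays would coincide.

So there is a first position at which the letters differ. The corresponding lifted pieces are disjoint and start on the same lift of the floor of $\Delta_1$ or $\Delta_2$. By (O), their order is the canonical order of these letters. This proves the claim.

**(c) Recovering the crossings.** Arcs with a common end in $P$ do not cross. For two arcs $a,b$ in general position with no common end, define
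$$\kappa(a,b)=|a\cap b|+\#\{(x,y): x<y,\ x\text{ a floor end of }a,\ y\text{ a floor end of }b\}\pmod 2 .$$
This is an isotopy invariant. Crossings appear or disappear in pairs, except when two floor ends pass each other, and then both terms change parity.

If $c$ is a chord, then
$$\kappa(c,b)=\kappa(b,c)=\#\{\text{ends of }b\text{ in }S(c)\}\pmod 2. \tag{4}$$
Indeed, $|c\cap b|$ has the parity of the number of ends of $b$ inside $c$, and the second term of $\kappa$ cancels the floor ends among them.

Now let $a,b\in\mathcal A$ have no common end. Let $a',b'$ be pieces of $a,b$ in the same $\Delta_i$. The decoder knows $\kappa(a',b')$, computed in $\Delta_i$. If one of the pieces is a chord, it is given by (4). Otherwise it is given by the type of $\mathcal A_i$.

Let $\Sigma$ be the sum of these values over all such pairs of pieces, and compare $\Sigma$ with $\kappa(a,b)$. Crossings contribute equally to both. The remaining contributions come from pairs of points $x\in a$, $y\in b$ on $I_1\cup\gamma\cup I_2$.

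- If $x,y$ lie in the same $I_i$, the pair contributes equally to both.
- If both lie on $\gamma$, the pair contributes 1 to $\Sigma$ and 0 to $\kappa(a,b)$, because the two floors order $\gamma$ oppositely.
- Otherwise, both contributions depend only on which of $I_1,\gamma,I_2$ contain $x$ and $y$.

By (a), the decoder knows how many points each arc has on $I_1$, on $\gamma$ and on $I_2$. So it can compute $\kappa(a,b)$. By (b), it then knows the parity of $|a\cap b|$. Since $|a\cap b|\le1$, it knows whether $a$ and $b$ cross.

**The recurrence.** Since $n_1+n_2=n$ and $n_i\le2n/3$, we have $n_1^2+n_2^2\le5n^2/9$. Hölder's inequality gives
$$(M_1n_1)^{2/3}+(M_2n_2)^{2/3}\le(M_1+M_2)^{2/3}(n_1^2+n_2^2)^{1/3}\le(5/9)^{1/3}(Mn)^{2/3}.$$
The message therefore has at most $\big(K+(5/9)^{1/3}C\big)(Mn)^{2/3}$ bits. For a sufficiently large absolute constant $C$, this completes the induction. ∎

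**Proof of the upper bound in Theorem 1.** We may delete isolated vertices and assume $m\ge1$. Enclose a simple drawing of $G$ in a disc. Its edges form a system, and making it taut gives an admissible system of weight $2m$.

Adjacent edges still do not cross. Independent edges still cross at most once, and their crossing parity $\kappa$ is unchanged. So the type determines the weak isomorphism class of the drawing, and Proposition 12 applies. ∎

## 5. The lower bound

We adapt the grid construction of [FPS] so that the long curves share endpoints. Put
$$k=\big\lceil(n^2/m)^{1/3}\big\rceil,\qquad l=\big\lfloor(m^2/n)^{1/3}/32\big\rfloor .$$
For large $n$ and $n/2\le m\le n^2$, we have $l\ge1$, $k^2l\le n/8$, $kl^2\le m/512$ and $kl=\Omega((mn)^{1/3})$.

For $x\in[k]$ and $y\in[2kl]$, draw a *short* edge from $(x,y)$ to $(x,y+\frac12)$. For $a\in[l]$ and $b\in[kl]$, draw a *long* polygonal edge from $(0,b)$ to $(k+1,(k+1)a+b)$ through the points
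$$\big(x,\ ax+b\pm\tfrac1{10}\big),\qquad x=1,\dots,k,$$
with arbitrary signs. The underlying graph $G$ is simple and does not depend on the signs. It has at most $8k^2l\le n$ vertices and $2k^2l+kl^2\le m$ edges.

Long edges with the same $a$ are disjoint. For long edges with different $a$, the difference of heights is strictly monotone. They therefore meet at most once, at a crossing or a common endpoint. So the drawing is simple, and any multiple crossing points can be perturbed away.

The long edge $(a,b)$ crosses the short edge starting at $(x,ax+b)$ exactly when its sign at $x$ is positive. All choices of the $k^2l^2$ signs thus give different sets of crossing pairs, and
$$T_w(G)\ge2^{k^2l^2}=2^{\Omega((mn)^{2/3})}.$$
This completes the proof of Theorem 1. ∎
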